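\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb}
\usepackage[textwidth=160mm,textheight=235mm,centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

\title[The one-phase problem for the logarithmic Laplacian]
{Free boundary regularity in the one-phase problem for the
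logarithmic Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove partial regularity in the one-phase Bernoulli problem for the
logarithmic Laplacian, the order-zero endpoint of the fractional
Alt--Caffarelli problem. Every minimizer $u$ is continuous and satisfies
$u\sqrt{\ln(1/d)}=1+O(1/\ln(1/d))$ in its positivity set, where $d$ is
the distance to the free boundary. This expansion holds uniformly, even
at singular points. Blow-ups are indicator functions of cones that fill
half of the space and minimize the $0$-fractional perimeter under
volume-preserving perturbations. In $\R^2$ and $\R^3$ the free boundary
is a $C^{1,\alpha}$ hypersurface. In $\R^n$, $n\geq4$, the same holds
outside a closed set of Hausdorff dimension at most $n-4$.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $n\geq2$ and let $\Omega\subset\R^n$ be open. We consider nonnegative
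local minimizers of
\begin{equation}\label{eq:J}
 \mathcal J(u)=\int_{\R^n}\ln|\xi|\,|\widehat u(\xi)|^2\,d\xi
 +|\{u>0\}\cap\Omega|,
\end{equation}
where $\widehat u$ is the unitary Fourier transform. Our subject is the
regularity of $u$ and of the free boundary $\Gamma=\partial E\cap\Omega$,
where $E=\{u>0\}\cap\Omega$. Minimizers are defined precisely
in~\eqref{eq:min}. A positive constant in front of either term
of~\eqref{eq:J} can be removed by multiplying $u$ by a constant.

The operator $L$ with symbol $\ln|\xi|$ is one half of the logarithmic
Laplacian $L_\Delta=\partial_s|_{s=0}(-\Delta)^s$ of Chen and
Weth~\cite{CW}. Put
\[
 K(h)=\frac{|h|^{-n}}{|\mathbb S^{n-1}|},\qquad
 \ell(t)=\ln\frac1t+\gamma_n,\qquad
 \cT_tu(x)=\int_{|h|>t}u(x+h)K(h)\,dh.
\]
By~\cite[Theorem~1.1]{CW}, there is an explicit constant $\gamma_n>0$
such that, for every $t>0$,
\begin{equation}\label{eq:L}
 Lu(x)=\int_{|h|<t}\bigl(u(x)-u(x+h)\bigr)K(h)\,dh
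 +\ell(t)u(x)-\cT_tu(x).
\end{equation}

\subsection{Main results}

With $|\xi|^{2s}$ in place of $\ln|\xi|$, the functional~\eqref{eq:J} is
that of Alt and Caffarelli~\cite{AC} for $s=1$ and that of Caffarelli,
Roquejoffre, and Sire~\cite{CRS} for $0<s<1$. In the fractional case,
minimizers grow like $d^s$, where $d=\dist(\cdot,\Gamma)$. Flat free
boundaries are $C^{1,\alpha}$~\cite{DR,DSS}, and the singular set has
dimension at most $n-3$~\cite{DS,EKPSS}. Ros-Oton and
Weidner~\cite{RW1,RW2} extended the growth and flatness theorems to
general classes of kernels of order $2s$.

These results rest on the rescaling $u(r\,\cdot)/r^s$ with $s>0$, and
they leave the case of order zero open. There the problem has no scale
invariance, indicator functions have finite energy, and rescaled
minimizers are not equicontinuous. To our knowledge, not even the
continuity of minimizers of~\eqref{eq:J} was known. We establish
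counterparts of all three results.

For $\varrho>0$, write $\Omega_\varrho=\{x:\dist(x,\Omega^c)>\varrho\}$.
The constants $c,C,\alpha,\varepsilon_0$ below are positive and depend
only on $n$. The radius $r_0>0$ depends only on $n$ and $\varrho$.
None of them depends on $u$.

\begin{theorem}\label{thm:growth}
Every minimizer $u$ in $\Omega$ is continuous in $\Omega$, and is a
smooth solution of $Lu=0$ in $E$. It has the following properties.
\begin{enumerate}
\item[\textup{(i)}] \textbf{Density estimates.}
For $z\in\Gamma\cap\Omega_\varrho$ and $r\leq r_0$,
\[
 |B_r(z)\cap E|\geq cr^n,\qquad |B_r(z)\setminus E|\geq cr^n.
\]
\item[\textup{(ii)}] \textbf{Boundary expansion.}
For $x\in E\cap\Omega_\varrho$ with $d(x)\leq r_0$,
\[
 \Bigl|u(x)\sqrt{\ln(1/d(x))}-1\Bigr|\leq\frac{C}{\ln(1/d(x))}.
\]
\end{enumerate}
\end{theorem}

Part~(ii) is the Bernoulli condition for $L$. It holds at every point of
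$\Gamma$ and along every approach from $E$. To leading order, the size
of $u$ therefore carries no information on the shape of $\Gamma$, and
flatness has to be measured on the set $E$.

\begin{theorem}\label{thm:flat}
Let $u$ be a minimizer, $z\in\Gamma\cap\Omega_\varrho$ and $r\leq r_0$.
If
\[
 \bigl|\bigl(E\,\triangle\,\{x_n>z_n\}\bigr)\cap B_r(z)\bigr|
 \leq\varepsilon_0r^n,
\]
then $E$ coincides in $B_{cr}(z)$ with $\{x_n>g(x')\}$, where
$|\nabla g|\leq1$ and $[\nabla g]_{C^\alpha}\leq Cr^{-\alpha}$.
\end{theorem}

Let $\Sigma$ be the relatively closed set of points near which $\Gamma$
is not a $C^{1,\alpha}$ hypersurface. For a set $F$ and a ball $B$, put
\[
 P_R(F;B)=\frac12\iint_{\{|x-y|<R\}\setminus(B^c\times B^c)}
 |\one_F(x)-\one_F(y)|K(x-y)\,dx\,dy.
\]
Up to a constant factor, these are the localized forms of the truncated
energies from which De Luca, Novaga, and Ponsiglione~\cite{DNP} obtain
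the $0$-fractional perimeter as $R\to\infty$.

\begin{theorem}\label{thm:singular}
Let $u$ be a minimizer in $\Omega$.
\begin{enumerate}
\item[\textup{(i)}] \textbf{Blow-ups.}
If $z\in\Gamma$ and $r_j\downarrow0$, then along a subsequence
\[
 \sqrt{\ln(1/r_j)}\,u(z+r_j\,\cdot)\longrightarrow\one_\cC
 \quad\text{in }L^2_{\rm loc}(\R^n),
\]
where $\cC$ is a cone of locally finite perimeter and
$|\cC\cap B_1|=|B_1|/2$.
\item[\textup{(ii)}] \textbf{Minimality of blow-ups.}
If $F\triangle\cC\subset B_T$ and $|F\cap B_T|=|\cC\cap B_T|$, then
\[
 \liminf_{R\to\infty}\bigl(P_R(F;B_T)-P_R(\cC;B_T)\bigr)\geq0.
\]
\item[\textup{(iii)}] \textbf{The singular set.}
If $n\leq3$, then $\Sigma=\emptyset$. If $n\geq4$, then $\Sigma$ has
Hausdorff dimension at most $n-4$.
\end{enumerate}
\end{theorem}

The bound in part~(iii) is one dimension better than the bound
of~\cite{DS,EKPSS} for $0<s<1$. We do not claim that it is optimal, and
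we do not treat regularity of $\Gamma$ beyond $C^{1,\alpha}$.

Free boundaries do occur. Take $0\leq g\in C_c^\infty(\R^n\setminus
\overline B_1)$ such that $K*g-1$ changes sign in $B_1$, and prescribe
$u=\sqrt{\ell(r)}\,g(\cdot/r)$ outside $\Omega=B_r$. In terms of
$v=\sqrt{\ell(r)}\,u(r\,\cdot)\one_{B_1}$, and up to a constant,
$r^{-n}\mathcal J(u)$ equals
\[
 \int_{B_1}\bigl(v^2-2v\,K*g+\one_{\{v>0\}}\bigr)
 +\frac1{\ell(r)}\int(\ln|\xi|-\gamma_n)|\widehat v|^2.
\]
The last integral is at least $-C\|v\|_2^2$. For small $r$ the direct
method gives a nonnegative minimizer, and the minimum tends to
$-\int_{B_1}((K*g)^2-1)_+$ as $r\to0$. This forces both phases to have
positive measure.

\subsection{Outline of the proofs}

\noindent\textbf{Proof of Theorem~\ref{thm:growth}.}
Set $v=\sqrt{\ell}\,u(z+r\,\cdot)$ with $\ell=\ell(r)$. The values of
$v$ outside $B_1$ act in $B_1$ as an almost constant source $\ell+H$.
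The terms of size $\ell$ in the energy then add up to
$\ell\int(v-\one_{\{v>0\}})^2$, and the sign of $H$ decides which phase
is favored. Two De Giorgi iterations show that one phase disappears from
$B_{1/2}$ if $|H|$ is large. Hence $H$ is bounded at free boundary
points, which determines $u$ up to a relative error $O(1/\ell)$.

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:flat}.}
Approximation by semilinear problems gives a stability inequality for
the measures $(\partial_eu)_\pm$. It implies that $(\partial_eu)_-$
vanishes in a smaller ball once it is small compared with
$(\partial_eu)_+$. This first yields a cone of monotone directions, and
then widens the cone at a geometric rate. No half-space solution or
barrier is needed, so the logarithmic corrections to the boundary
profile do not affect the rate.

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:singular}.}
The natural Weiss energy tends to zero at every free boundary point.
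We show that, multiplied by $\ell(r)$ and corrected by a mean value of
the harmonic extension, it is bounded and monotone up to an integrable
error. Blow-ups are therefore cones of density $1/2$. Stability
classifies them in dimensions two and three, and dimension reduction
concludes the proof.

\subsection{Related results and methods}

For the classical problem, the monotonicity formula is due to
Weiss~\cite{W}, and the first dimension with singular minimizers is
seven~\cite{DJ,JS,OAI}. The improvement of a cone of monotone directions
goes back to Caffarelli~\cite{C}. Lemmas which turn almost monotonicity
into monotonicity are standard for obstacle problems; see~\cite{CSS}.
Stable cones of the fractional problem are studied in~\cite{FR}.

For the logarithmic Laplacian in fixed regular domains, the optimal
decay $(\ln(1/d))^{-1/2}$ was found by Hern\'andez-Santamar\'ia,
L\'opez R\'ios, and Salda\~na~\cite{HLS}. Sen~\cite{Sen} proved
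continuity of the corresponding quotient in $C^{1,1}$ domains, and a
Pohozaev identity in strictly star-shaped ones. The harmonic extension
to $\R^{n+2}$ is due to Chen, Hauer, and Weth~\cite{CHW}. Splitting a far
field into a constant and a remainder with faster decay is a device
from~\cite{DSV}; it is used for rescaled fractional-logarithmic
operators in~\cite[Section~4.1]{CCH}.

The derivation of $BV$ bounds from the interaction of $(\partial_eu)_+$
with $(\partial_eu)_-$ is due to Cinti, Serra, and Valdinoci~\cite{CSV},
after~\cite{SV}. Tsiamis~\cite{Ts} classified the limits as
$s\downarrow0$ of stable $s$-minimal cones in $\R^3$, and
Thompson~\cite{Th} proved flatness of such cones for all $s\in(0,1)$.
Lemma~\ref{lem:cones} is the case $s=0$ of Thompson's argument, which
uses the test functions of~\cite{Ts}. We include the proof because our
cones are not known beforehand to be smooth or to be limits of
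$s$-minimal cones.

\medskip
Section~\ref{sec:density} proves Theorem~\ref{thm:growth}, and
Section~\ref{sec:stability} derives the stability inequalities.
Theorems~\ref{thm:flat} and~\ref{thm:singular} are proved in
Sections~\ref{sec:flat} and~\ref{sec:singular}.

\section{The quadratic form and density estimates}\label{sec:density}

We fix $\varrho>0$ and decrease $r_0$ finitely many times. Since
$\varrho$ is arbitrary, an estimate already proved may be used in
$\Omega_{\varrho/2}$. In double integrals we abbreviate $K=K(x-y)$ and
$\delta v=v(x)-v(y)$.

\subsection{The quadratic form and its scaling}

Let $\cH$ be the space of $v\in L^2(\R^n)$ with
$\int\ln(e+|\xi|)|\widehat v|^2<\infty$, or equivalently
$\iint_{|x-y|<1}|\delta v|^2K<\infty$. It is preserved by smooth cutoffs
and by composition with Lipschitz maps fixing $0$. Its bounded elements
form an algebra containing the indicator functions of balls. Bounded
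subsets of $\cH$ supported in a fixed ball are precompact in $L^2$.

Let $\cH_c(\Omega)$ consist of the elements of $\cH$ with compact support
in $\Omega$. Let $\mathcal V(\Omega)$ consist of all
$u\in L^1((1+|x|)^{-n}dx)$ such that $\eta u\in\cH$ for every
$\eta\in C_c^\infty(\Omega)$. For $u\in\mathcal V(\Omega)$,
$\varphi\in\cH_c(\Omega)$ and any $t>0$, the form of $L$ is
\begin{equation}\label{eq:form}
 \cB(u,\varphi)=\frac12\iint_{|x-y|<t}\delta u\,\delta\varphi\,K
 +\int(\ell(t)u-\cT_tu)\varphi
 =\lim_{\tau\downarrow0}\int(\ell(\tau)u-\cT_\tau u)\varphi.
\end{equation}
The last expression gives, for cutoff functions $\eta$,
\begin{gather}
 \cB(u,\varphi)=-\iint\varphi(x)u(y)K
 \quad\text{if }u,\varphi\geq0\text{ and }u\varphi=0,\label{eq:disjoint}\\
 \cB(\eta w,\eta w)=\cB(w,\eta^2w)+\cR_\eta(w),\qquad
 \cR_\eta(w):=\frac12\iint w(x)w(y)|\delta\eta|^2K.\label{eq:comm}
\end{gather}
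If $w\in\cH_c(\R^n)$ and $|\{w\neq0\}|\leq Y$, then
\begin{equation}\label{eq:FK}
 \cB(w,w)=\int\ln|\xi|\,|\widehat w|^2
 \geq\Bigl(\frac1n\ln\frac1Y-C\Bigr)\|w\|_2^2.
\end{equation}
To see this, use $|\widehat w|^2\leq Y\|w\|_2^2$ and
$\ln|\xi|\geq\ln t-\ln_+(t/|\xi|)$ with $t=Y^{-1/n}$.

A \emph{minimizer} in $\Omega$ is a function $u\in\mathcal V(\Omega)$,
nonnegative in $\R^n$, such that
\begin{equation}\label{eq:min}
 \mathcal I(\varphi):=2\cB(u,\varphi)+\cB(\varphi,\varphi)
 +\int\bigl(\one_{\{u+\varphi>0\}}-\one_{\{u>0\}}\bigr)\geq0
 \quad\text{for all }\varphi\in\cH_c(\Omega).
\end{equation}
From now on $u$ is a minimizer. Variations that do not enlarge the
positivity set give
\begin{equation}\label{eq:EL}
 Lu\leq0\ \text{in }\Omega,\qquad
 \cB(u,\varphi)=0\ \text{ if }\varphi=0\text{ a.e.\ in }\{u=0\}.
\end{equation}
The symbol of $L$ shows that
\begin{equation}\label{eq:scaling}
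 L\bigl(u(z+r\,\cdot)\bigr)=(Lu+u\ln r)(z+r\,\cdot).
\end{equation}
Thus, with $\ell=\ell(r)$, the function
\[
 v_{z,r}=\sqrt\ell\,u(z+r\,\cdot)
\]
minimizes $\cB_\ell(v,v)+\ell|\{v>0\}|$ in the sense of~\eqref{eq:min}.
Here $\cB_\ell$ is given by~\eqref{eq:form} with $\ell-\ln t$ in place of
$\ell(t)$. We define $H=H(z,r)$ by
\[
 \ell+H=\frac1{|\mathbb S^{n-1}|}\int_{|y|>1}
 \frac{v_{z,r}(y)}{(1+|y|)^n}\,dy.
\]

The following local bound is as in~\cite[(3.3)]{Sen}.

\begin{lemma}\label{lem:sup}
There is $r_*=r_*(n)>0$ such that, if $r\leq r_*$ and
$B_{4r}(z)\subset\Omega$, then
\[
 \|u\|_{L^\infty(B_{2r}(z))}\leq\frac{CA(z,r)}{\ell(r)},\qquad
 A(z,r):=\int\frac{u(y)\,dy}{(r+|y-z|)^n}.
\]
\end{lemma}

\begin{proof}
Let $z=0$. After mollification we may assume that $u\geq0$ is smooth and
$Lu\leq0$ in $B_{3r}$. Let $x\in B_{3r}$ maximize $(3r-|x|)^nu(x)$, and
put $t=(3r-|x|)/2$. Then $u(x+h)\leq(1+C|h|/t)u(x)$ for $|h|<t$.
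By~\eqref{eq:L},
\[
 (\ell(t)-C)u(x)\leq\cT_tu(x)\leq C(r/t)^nA(0,r).
\]
For small $r_*$ we have $\ell(t)-C\geq\ell(r)/2$, and the claim follows.
\end{proof}

\subsection{Filling and emptying a ball}

For $v=v_{z,r}$, $1/2<\rho\leq1$ and $x\in B_\rho$, put
\[
 G_\rho(x)=\int_{|y|>\rho}v(y)K(x-y)\,dy\geq\ell+H,\qquad
 \lambda_\rho(x)=1+\ln\frac1{\rho-|x|}.
\]
Both iterations use the radii $\rho_k=\frac12+\frac1{k+2}$, for which
\begin{equation}\label{eq:average}
 \frac1{\rho_k-\rho_{k+1}}\int_{\rho_{k+1}}^{\rho_k}
 \lambda_\rho^2\one_{B_\rho}\,d\rho
 \leq C\ln^2(k+2)\one_{B_{\rho_k}}.
\end{equation}

\begin{lemma}\label{lem:fill}
Let $z,r$ be as in Lemma~\ref{lem:sup}, $v=v_{z,r}$ and $H\geq-\ell/2$.
Then
\begin{equation}\label{eq:deficit}
 \int_{B_1\cap\{v>0\}}(1-v)_+^2\leq\frac{C(1+H_-)}\ell.
\end{equation}
Moreover, $v>0$ a.e.\ in $B_{1/2}$ in each of the following cases:
\begin{enumerate}
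\item[\textup{(a)}] $H\geq C_0$, for a constant $C_0=C_0(n)$;
\item[\textup{(b)}] $H\geq-N$ and $\int_{B_1}(1-v)_+\leq\kappa_N$, for
a constant $\kappa_N>0$ depending only on $n,N$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{Step 1: An energy inequality.}
For $b\geq0$, set $a=\ell/(\ell+b)$, $w=(1-v/a)_+\one_{B_\rho}$ and
$Z=\{v=0\}\cap B_\rho$. We use the competitor
\[
 \widetilde v=v+aw=a\one_{B_\rho}+(v-a)_+\one_{B_\rho}+v\one_{B_\rho^c}.
\]
By~\eqref{eq:form},
$\cB_\ell(\one_{B_\rho},w)\leq\int(\ell+\lambda_\rho)w$. Together
with~\eqref{eq:disjoint}, this gives
\[
 \cB_\ell(\widetilde v,w)\leq\int(a\ell+a\lambda_\rho-\ell-H)w
 \leq a\int(\lambda_\rho-b/2-H)w,
\]
because $\ell-a\ell=ab$ and $H/a=H+Hb/\ell\geq H-b/2$. Minimality reads
$a^2\cB_\ell(w,w)\leq2a\cB_\ell(\widetilde v,w)+\ell|Z|$. Hence
\[
 \cB_\ell(w,w)+(b+2H)\int w\leq(\ell+2b+b^2)|Z|+2\int\lambda_\rho w.
\]

Suppose that $\int w\leq Y\leq|B_1|$. Then $|\{w>1/2\}|\leq2Y$, so the
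integral of $K(x-\cdot)$ over $B_2(x)\cap\{w\leq1/2\}$ is at least
$\frac1n\ln(|B_1|/Y)$ for every $x$. Since $w=1$ on $Z$,
formula~\eqref{eq:form} with $t=2$ yields
\[
 \cB_\ell(w,w)\geq\frac{|Z|}{4n}\ln\frac{|B_1|}Y+(\ell-1)\int w^2.
\]
Using $|Z|\leq\int\lambda_\rho w$, we obtain
\begin{equation}\label{eq:fill}
 (\ell-1)\int_{\{v>0\}}w^2
 +\Bigl(\frac1{4n}\ln\frac{|B_1|}Y-2b-b^2\Bigr)|Z|
 +(b+2H)\int w\leq3\int\lambda_\rho w.
\end{equation}
The choice $b=0$, $\rho=1$, $Y=|B_1|$ proves~\eqref{eq:deficit}.

\step{Step 2: Iteration.}
Let $t\geq0$ satisfy $\int_{B_1}(1-v)_+\leq|B_1|e^{-t}$. Define
$Y_k=|B_1|e^{-t-k}$, let $b_k\geq0$ solve $2b_k+b_k^2=(t+k)/(4n)$, and
put
\[
 a_k=\frac{\ell}{\ell+b_k},\qquad y_k=\int_{B_{\rho_k}}(1-v/a_k)_+.
\]
Then $y_0\leq Y_0$. Suppose that $y_k\leq Y_k$ and $b_k+2H>0$.
Averaging~\eqref{eq:fill} with $b=b_k$ and $Y=Y_k$ over
$\rho\in(\rho_{k+1},\rho_k)$ gives
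\[
 (b_k+2H)y_{k+1}\leq C\ln^2(k+2)Y_k.
\]
The induction closes if $b_k+2H\geq eC\ln^2(k+2)$ for all $k$. As
$b_k\geq c\sqrt{t+k}-1$, this holds in case~(a) with $t=0$, and in
case~(b) with $t$ large in terms of $N$. Then
$|\{v=0\}\cap B_{1/2}|\leq y_k\to0$.
\end{proof}

Until continuity is proved, $\Gamma$ denotes the set of $z\in\Omega$ such
that both $E$ and $\{u=0\}$ have positive measure in every ball centered
at $z$.

\begin{proposition}\label{prop:field}
Let $z\in\Gamma\cap\Omega_\varrho$, $r\leq r_0$ and $v=v_{z,r}$. Then
\begin{gather}
 v\leq C\ \text{in }B_{1/\sqrt r},\qquad
 \int_{|y|>R}\frac{v(y)}{|y|^{n+1}}\,dy\leq\frac C{\sqrt R}
 \quad\text{for }R\geq1,\label{eq:bounds}\\
 |H|\leq C,\qquad\int_{B_1}v\geq c,\qquad
 |B_1\cap\{v>0\}|\geq c,\qquad|B_1\cap\{v=0\}|\geq c.\label{eq:density}
\end{gather}
\end{proposition}

\begin{proof}
\step{Step 1: Upper bounds.}
By Lemma~\ref{lem:fill}(a), $H(z,t)\leq C_0$ for $t\leq\sqrt r$. Thus
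\[
 \int_{|y-z|>t}\frac{u(y)\,dy}{(t+|y-z|)^n}\leq C\sqrt{\ell(t)}.
\]
Summing over $t=2^{-j}\sqrt r$ with weights $2^{-jn}$, we get
$A(z,\sqrt r)\leq C\sqrt\ell$. Since $\ell(\sqrt r)\geq\ell/2$,
Lemma~\ref{lem:sup} gives the first bound in~\eqref{eq:bounds}. For
$R\geq r^{-1/2}$, the integral in~\eqref{eq:bounds} is at most
$CR^{-1}\sqrt\ell A(z,\sqrt r)\leq C\ell/R\leq CR^{-1/2}$. For smaller
$R$, we combine this with the first bound.

\step{Step 2: Removing the positive phase.}
By~\eqref{eq:bounds}, $G_\rho\leq\ell+H+C\lambda_\rho$. Since
$-\ell\leq H\leq C_0$, it follows that
\[
 G_\rho^2\leq\ell\,(\ell+H+C\lambda_\rho^2).
\]
Let $w=v\one_{B_\rho}$ and $m(\rho)=|\{w>0\}|\leq Y\leq|B_1|$.
By~\eqref{eq:EL}, $\cB_\ell(v,w)=0$. Comparison with $v-w$
and~\eqref{eq:disjoint} give
$\ell m(\rho)\leq\cB_\ell(w,w)=\int wG_\rho$. By~\eqref{eq:FK},
$\cB_\ell(w,w)\geq\Lambda\|w\|_2^2$ with
$\Lambda=\ell+\frac1n\ln(|B_1|/Y)-C>0$. The Cauchy--Schwarz inequality
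now yields $\ell\Lambda m(\rho)\leq\int_{\{w>0\}}G_\rho^2$. Therefore
\[
 \Bigl(\frac1n\ln\frac{|B_1|}Y-H\Bigr)m(\rho)
 \leq C\int_{\{w>0\}}\lambda_\rho^2.
\]
Write $m(1)=|B_1|e^{-t}$. If $t/n-H$ exceeds a suitable $C_1(n)$,
then~\eqref{eq:average} and induction give $m(\rho_k)\leq|B_1|e^{-t-k}$
for all $k$. This means $m(1/2)=0$, contrary to $z\in\Gamma$. Hence
$t/n-H\leq C_1$. In particular, $H\geq-C_1$ and $m(1)\geq c$.

\step{Step 3: The zero phase.}
Lemma~\ref{lem:fill}(b) with $N=C_1$ gives $\int_{B_1}(1-v)_+\geq c$.
By~\eqref{eq:deficit}, the set $\{v>0\}$ contributes at most
$C\ell^{-1/2}$ to this integral. For small $r_0$ we conclude that
$|B_1\cap\{v=0\}|\geq c$ and $\int_{B_1}v\geq m(1)-C\ell^{-1/2}\geq c$.
\end{proof}

\subsection{The boundary expansion}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:growth}}]
By~\eqref{eq:density} and the Lebesgue density theorem, the relatively
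closed set $\Gamma$ is null. Near each point of $\Omega\setminus\Gamma$,
either $u=0$ a.e.\ or $u>0$ a.e. In the second case $Lu=0$
by~\eqref{eq:EL}, so $L(\zeta u)$ is smooth where a cutoff $\zeta$ equals
one. At high frequencies $1/\ln|\xi|$ is a symbol of order zero, and its
kernel is smooth away from the origin~\cite[Chapter~VI]{St}. Thus $u$ is
smooth near the point. It cannot vanish there, since~\eqref{eq:L} would
give $Lu<0$. Setting $u=0$ on $\Gamma$, we obtain a continuous function
by~\eqref{eq:bounds}, and the two definitions of $\Gamma$ agree.
Part~(i) is contained in~\eqref{eq:density}.

For part~(ii), let $r=d(x)=|x-z|$ with $z\in\Gamma$, $v=v_{z,r}$ and
$p=(x-z)/r$. Then $v>0$ in $B_1(p)$ and $M:=\sup_{B_2}v\leq C$.
Proposition~\ref{prop:field} gives $|\cT_{1/4}v-\ell|\leq C$ in $B_2$.
Let $y$ maximize $v-16M|\cdot-p|^2$ over $\overline B_{1/2}(p)$. Then
$|y-p|\leq1/4$, $v(p)\leq v(y)$, and $v(y)-v(y+h)\geq-C|h|$ for
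$|h|<1/4$. The rescaled equation at $y$ yields
\[
 (\ell+\ln4)v(y)\leq\cT_{1/4}v(y)+C\leq\ell+C.
\]
Hence $v(p)\leq1+C/\ell$. Minimizing $v+16M|\cdot-p|^2$ gives
$v(p)\geq1-C/\ell$. Since $\ell=\ln(1/d(x))+\gamma_n$, part~(ii) follows.
\end{proof}

\section{Stability inequalities}\label{sec:stability}

We show that $u\in BV_{\rm loc}$ near $\Gamma$ and derive a second
variation inequality for the measure $Du$. No regularity of $\Gamma$ is
assumed. For $f\in BV(U)$ we write $Df=\nu|Df|$, and
$\Psi(Df)=\Psi(\nu)|Df|$ if $\Psi$ is positively $1$-homogeneous. We put
\[
 I(f;U)=|Df|(U)+\sup_{|e|=1}\iint_{U\times U}
 K\,d(\partial_ef)_+\,d(\partial_ef)_-.
\]

\subsection{Compactness and the second variation}

A bound on $I$ prevents cancellation in the limit.

\begin{lemma}\label{lem:closure}
Let $U$ be a ball, $f_j\to f$ in $L^1(U)$ and $\sup_jI(f_j;U)<\infty$.
Then $I(f;U)\leq\liminf_jI(f_j;U)$, and for all
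$h\in C_c(U\times\mathbb S^{n-1})$,
\[
 \int h(x,\nu_j(x))\,d|Df_j|\longrightarrow\int h(x,\nu(x))\,d|Df|.
\]
\end{lemma}

\begin{proof}
Fix $e$, and let $\mu_\pm$ be weak limits of $(\partial_ef_j)_\pm$ along a
subsequence. By lower semicontinuity, $\iint K\,d\mu_+d\mu_-<\infty$.
Let $\mu=\min\{\mu_+,\mu_-\}$. A partition into cubes and the
Cauchy--Schwarz inequality give
$(\mu\otimes\mu)(\{|x-y|<t\})\geq c_Ut^n\mu(U)^2$ for $t<1$. Hence
$\iint K\,d\mu\,d\mu=\infty$ unless $\mu=0$. It follows that
$\mu_\pm=(\partial_ef)_\pm$, which proves the first claim. Integrating
over $e\in\mathbb S^{n-1}$ shows that $|Df_j|$ converges weakly to $|Df|$.
The second claim is then Reshetnyak's continuity
theorem~\cite[Theorem~2.39]{AFP}.
\end{proof}

We use two families of functions $\Psi\geq0$. For each of them,
$\Phi=\frac12\nabla(\Psi^2)$ is Lipschitz, $|\Phi|\leq2\Psi$ and
$\Phi(p)\cdot p=\Psi(p)^2$. With $\Xi(p,q)=\Psi(p)\Psi(q)-\Phi(p)\cdot q$,
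they are
\begin{align}
 \Psi(p)&=(p\cdot e)_-,&
 \Xi(p,q)&=(p\cdot e)_-(q\cdot e)_+,&&|e|=1,\label{eq:typeA}\\
 \Psi(p)&=|p|-a\cdot p,&
 \Xi(p,q)&=\Psi(p)\bigl(|q|-q\cdot p/|p|\bigr),&&|a|\leq1.\label{eq:typeB}
\end{align}
In both cases $\Xi\geq0$. We say that $f$ is \emph{stable in $U$ with
error $\sigma$}, for a class of test functions $\phi$, if for all these
$\Psi$ and $\phi$, with $W=\Psi(Df)$,
\begin{equation}\label{eq:stab}
\begin{aligned}
 &\iint_{U\times U}\phi(x)^2\,\Xi(\nu(x),\nu(y))K\,d|Df|\,d|Df|\\
 &\qquad\leq\frac12\iint_{U\times U}|\delta\phi|^2K\,dW\,dW
 +\sigma\int\phi^2\,dW.
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:stab}
Assume $\Gamma\cap\Omega_\varrho\neq\emptyset$. Let
$x_0\in\Omega_\varrho$, $\rho\leq r_0$ and $f=u(x_0+\rho\,\cdot)/M$, where
$M>0$ is such that
\[
 \|f\|_{L^\infty(B_5)}+\int_{|y|>5}f(y)|y|^{-n-1}\,dy\leq1.
\]
Then $I(f;B_3)\leq C$, and $f$ is stable in $B_2$ with error $C$ for
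$\phi\in C_c^\infty(B_1)$.
\end{proposition}

\begin{proof}
\step{Step 1: Uniqueness.}
By Theorem~\ref{thm:growth}(i), after decreasing $r_0$ there is a nonzero
$\chi\geq0$ in $C_c^\infty(E\setminus\overline B_{4\rho}(x_0))$. Suppose
that $\varphi\in\cH$ vanishes outside $B_{4\rho}(x_0)$ and that
$\mathcal I(\varphi)\leq0$. Since
\[
 0\leq\mathcal I(\varphi_+)+\mathcal I(-\varphi_-)
 =\mathcal I(\varphi)+2\cB(\varphi_+,\varphi_-),
\]
identity~\eqref{eq:disjoint} shows that $\varphi$ has one sign. Also
$\mathcal I(\varphi+t\chi)\geq0=\mathcal I(\varphi)$ for all $t$, whence
$\cB(u+\varphi,\chi)=0=\cB(u,\chi)$. By~\eqref{eq:disjoint} again,
$\varphi=0$.

\step{Step 2: Approximation.}
The function $f$ minimizes $\cB_\ell(f,f)+M^{-2}|\{f>0\}|$ with
$\ell=\ell(\rho)$. The form $\cB_\ell$ is coercive on
$\cH_0=\{\varphi\in\cH:\varphi=0\text{ outside }B_4\}$. Put
$\Theta_\varepsilon(t)=t_+^3/(\varepsilon^3+t_+^3)$, and let
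$\varphi_\varepsilon\in\cH_0$ minimize
\[
 2\cB_\ell(f,\varphi)+\cB_\ell(\varphi,\varphi)
 +M^{-2}\int_{B_4}\bigl(\Theta_\varepsilon(f+\varphi)-\one_{\{f>0\}}\bigr).
\]
The minimum is nonpositive, so $\varphi_\varepsilon$ is bounded in
$\cH_0$. By Fatou's lemma and Step~1, every weak limit is zero. Put
$f_\varepsilon=f+\varphi_\varepsilon$. Then
$\Theta_\varepsilon(f_\varepsilon)\to1$ in measure on $B_4\cap\{f>0\}$, and
$\limsup\int_{B_4}\Theta_\varepsilon(f_\varepsilon)\leq|B_4\cap\{f>0\}|$.
Consequently,
\begin{equation}\label{eq:approx}
 f_\varepsilon\to f\ \text{in }L^2(B_4),\qquad
 \Theta_\varepsilon(f_\varepsilon)\to\one_{\{f>0\}}\ \text{in }L^1(B_4).
\end{equation}
Let $p(t)=t\ln(1/\rho)+\Theta_\varepsilon'(t)/(2M^2)$, a $C^1$ function
with bounded derivative. The first and second variations give
\begin{equation}\label{eq:semilinear}
 Lf_\varepsilon+p(f_\varepsilon)=0\ \text{in }B_4,\qquad
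 Q(\varphi):=\cB(\varphi,\varphi)+\int p'(f_\varepsilon)\varphi^2\geq0
 \ \text{on }\cH_0.
\end{equation}

\step{Step 3: The $BV$ estimate.}
Fix $0\leq\eta\in C_c^\infty(B_4)$ with $\eta=1$ on $B_3$. For $w\in L^2$
supported in $B_6$,
\begin{equation}\label{eq:order2}
 |\cR_\eta(w)|\leq C\|w\|_{H^{-1}}^2.
\end{equation}
Indeed, on $B_6\times B_6$ we have
$|\delta\eta|^2K=\sum a_{ij}(x,y)k_{ij}(x-y)$, where
$a_{ij}\in C_c^\infty(\R^{2n})$ and $k_{ij}$ is $h_ih_j|h|^{-n}$ times a
smooth cutoff. We have $|\widehat k_{ij}(\xi)|\leq C(1+|\xi|)^{-2}$, and
multiplication by $e^{i\theta\cdot x}$ has norm at most $C(1+|\theta|)$ on
$H^{-1}$. Writing $a_{ij}$ as a Fourier integral proves~\eqref{eq:order2}.

The function $a=f_\varepsilon\one_{B_5}$ satisfies $\|a\|_2\leq C$ for
small $\varepsilon$, and $La+p(a)=g:=K*(f\one_{B_5^c})$ in $B_4$. The
first and second derivatives of $g$ are bounded by $C$ there. Let
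$w^t,g^t$ be the difference quotients of $a,g$ in a unit direction $e$.
On the support of $\eta$ we have $Lw^t+P^tw^t=g^t$, with
$|P^t|\leq\|p'\|_\infty$ and $\|w^t\|_{H^{-1}}\leq C$.
By~\eqref{eq:comm} and~\eqref{eq:order2},
\[
 \cB(\eta w^t,\eta w^t)+\int P^t(\eta w^t)^2
 =\cR_\eta(w^t)+\int g^t\eta^2w^t\leq C.
\]
Since $\ln|\xi|\to\infty$ and $|\widehat{\eta w^t}(\xi)|\leq C(1+|\xi|)$,
the functions $\eta w^t$ are bounded in $\cH$ for fixed $\varepsilon$.
Thus $w=\partial_ef_\varepsilon$ satisfies $\eta w\in\cH$ and
$Q(\eta w)\leq C$. By~\eqref{eq:form},
\begin{equation}\label{eq:pm}
 4\iint(\eta w_+)(x)(\eta w_-)(y)K=Q(\eta w)-Q(\eta|w|)\leq C.
\end{equation}
In particular, $\int\eta w_+\int\eta w_-\leq C$. As $|\int\eta w|\leq C$,
we obtain $I(f_\varepsilon;B_3)\leq C$. Lemma~\ref{lem:closure} gives
$I(f;B_3)\leq C$.

\step{Step 4: Stability of $f_\varepsilon$.}
Take $\zeta\in C_c^\infty(B_3)$ with $\zeta=1$ on $B_2$. Put
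$V=\nabla(\zeta f_\varepsilon)$ and $W=\Psi(V)$. In $B_1$,
\[
 LV+p'(f_\varepsilon)V=\widetilde g:=\nabla K*((1-\zeta)f_\varepsilon),
 \qquad|\widetilde g|\leq C.
\]
We test this system with $\phi^2\Phi(V)$. By~\eqref{eq:form},
\[
 \cB(V,\phi^2\Phi(V))-\cB(W,\phi^2W)=\iint\phi(x)^2\Xi(V(x),V(y))K.
\]
Together with~\eqref{eq:comm}, this yields
\[
 \iint\phi(x)^2\Xi(V(x),V(y))K+Q(\phi W)
 =\cR_\phi(W)+\int\phi^2\widetilde g\cdot\Phi(V).
\]
Here $Q(\phi W)\geq0$. Since $\|V\|_1\leq C$, pairs outside
$B_2\times B_2$ contribute at most $C\int\phi^2W$ to $\cR_\phi(W)$.
Thus $f_\varepsilon$ satisfies~\eqref{eq:stab} with $U=B_2$ and
$\sigma=C$.

\step{Step 5: Passage to the limit.}
By Lemma~\ref{lem:closure}, the left side of~\eqref{eq:stab} is lower
semicontinuous as $\varepsilon\to0$. The right side passes to the limit
away from the diagonal, with any mass on $\partial B_2$ absorbed in the
error term. It remains to show that
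\begin{equation}\label{eq:diagonal}
 \lim_{t\to0}\limsup_{\varepsilon\to0}
 \iint_{B_3\times B_3,\ |x-y|<t}
 \frac{|\nabla f_\varepsilon(x)||\nabla f_\varepsilon(y)|}{|x-y|^{n-2}}=0.
\end{equation}
The Bessel kernel $k_t$ of the multiplier $t^2/(1+t^2|\xi|^2)$ satisfies
$c|h|^{2-n}\one_{B_t}\leq k_t\leq Ct^2K$. By~\eqref{eq:pm}, for
$w=\partial_ef_\varepsilon$,
\[
 \iint|\eta w|(x)|\eta w|(y)k_t(x-y)
 \leq\int\frac{t^2|\widehat{\eta w}|^2}{1+t^2|\xi|^2}\,d\xi+Ct^2.
\]
As $\varepsilon\to0$, $\eta w$ converges in $H^{-1}$. The resulting bound
tends to zero with $t$, by dominated convergence. Since $k_t$ is positive
definite, the Cauchy--Schwarz inequality controls products of different
partial derivatives. This proves~\eqref{eq:diagonal}.
\end{proof}

\subsection{Estimates at free boundary points}

\begin{corollary}\label{cor:scaled}
Let $z\in\Gamma\cap\Omega_\varrho$, $T\geq1$, $Tr\leq r_0$ and
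$v=v_{z,r}$. Put $\kappa=\sqrt{\ell(r)/\ell(Tr)}\leq\sqrt T$. Then
\begin{gather}
 |Dv|(B_1)\geq c,\qquad|Dv|(B_\rho(x))\leq C\kappa\rho^{n-1}
 \quad\text{for }x\in B_T,\ \rho\leq3T,\label{eq:morrey}\\
 I(v;B_{3T})\leq C_T,\qquad
 \|v-\one_{\{v>0\}}\|_{L^2(B_T)}\leq C_T/\ell(r).\label{eq:L2}
\end{gather}
Moreover, $v$ is stable in $B_{2T}$ with error $CT^{-1/2}$ for
$\phi\in C_c^\infty(B_T)$.
\end{corollary}

\begin{proof}
The lower bound in~\eqref{eq:morrey} follows from~\eqref{eq:density} and
the Poincar\'e inequality. By~\eqref{eq:bounds} at radius $Tr$,
Proposition~\ref{prop:stab} applies with $M=C\ell(Tr)^{-1/2}$ at all
centers in $B_{Tr}(z)$ and all radii up to $Tr$. After rescaling, this
gives the upper bound in~\eqref{eq:morrey}, the bound on $I$, and
stability with error $C\kappa/T$.

Let $\widetilde d$ be the distance to the free boundary of $v$. By
Theorem~\ref{thm:growth}(ii),
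\[
 |v-1|\leq C_T(1+|\ln\widetilde d|)/\ell(r)\quad\text{in }B_T\cap\{v>0\}.
\]
The lower bound in~\eqref{eq:morrey} at radius $tr$ shows that a ball of
radius $t\leq1$ centered on this free boundary in $B_{2T}$ has
$|Dv|$-mass at least $ct^{n-1/2}$. There are thus at most $C_Tt^{1/2-n}$
disjoint balls of this kind. Hence
$|B_T\cap\{\widetilde d<t\}|\leq C_T\sqrt t$, and~\eqref{eq:L2} follows.
\end{proof}

\begin{corollary}\label{cor:limits}
Let $z_j\in\Gamma\cap\Omega_\varrho$ and $r_j\to0$. Along a subsequence,
$v_j=v_{z_j,r_j}$ and $\one_{\{v_j>0\}}$ converge in $L^2_{\rm loc}$ to
the same function $\one_\cC$. It satisfies
$|D\one_\cC|(B_\rho(x))\leq C\rho^{n-1}$ and
$I(\one_\cC;B_\rho(x))<\infty$ for all balls. It is stable in $\R^n$ with
error $0$ for $\phi\in C_c^\infty(\R^n)$.
\end{corollary}

\begin{proof}
For fixed $T$ we have $\kappa\to1$. Apply Corollary~\ref{cor:scaled},
compactness in $BV$ and Lemma~\ref{lem:closure}. The right side
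of~\eqref{eq:stab} is uniformly integrable near the diagonal
by~\eqref{eq:morrey}. Finally, let $T\to\infty$.
\end{proof}

\section{Flat free boundaries}\label{sec:flat}

Theorem~\ref{thm:flat} follows from repeated use of the next lemma.

\begin{lemma}\label{lem:positive}
For every $N\geq1$ there is $\eta=\eta(n,N)>0$ with the following
property. Let $v,T$ be as in Corollary~\ref{cor:scaled} and $e\in\R^n$.
Let $\mu_\pm$ be the restrictions of $(\partial_ev)_\pm$ to $B_{2T}$.
Suppose that $\mu_+(B_1)\geq1$, that $\mu_-(B_\rho(x))\leq N\rho^{n-1}$
for $x\in B_1$ and $\rho\leq1$, and that
\[
 \int\frac{d\mu_-(y)}{(1+|y|)^n}+\frac{|e|}{\sqrt T}\leq\eta.
\]
Then $\partial_ev\geq0$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
Inequality~\eqref{eq:stab} for the family~\eqref{eq:typeA} gives, for
$\phi\in C_c^\infty(B_1)$,
\begin{equation}\label{eq:cacc}
 c\int\phi^2d\mu_-\leq\iint|\delta\phi|^2K\,d\mu_-d\mu_-
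 +C\eta\int\phi^2d\mu_-.
\end{equation}
Put $t_k=\frac12+2^{-k-1}$ and $m_k=\mu_-(B_{t_k})$. We prove by induction
that $m_k\leq2^n\eta\,4^{-nk}$. This holds for $k=0$; assume it up to $k$.
Choose $\phi=1$ on $B_{t_{k+1}}$, supported in $B_{(t_k+t_{k+1})/2}$, with
$|\nabla\phi|\leq C2^k$. For $j<k$, the annulus
$B_{t_j}\setminus B_{t_{j+1}}$ has distance at least $2^{-j-4}$ from the
support of $\phi$. Hence, for $x$ in this support,
\[
 \int_{|y|\geq t_k}K(x-y)\,d\mu_-(y)
 \leq C\eta+C\sum_{j<k}2^{nj}m_j\leq C\eta.
\]
For small $\eta$, the pairs outside $B_{t_k}\times B_{t_k}$ and the last
term of~\eqref{eq:cacc} are therefore absorbed by its left side. We get
\[
 m_{k+1}\leq C4^k\iint_{B_{t_k}\times B_{t_k}}
 \frac{d\mu_-\,d\mu_-}{|x-y|^{n-2}}
 \leq CN4^km_k^{1+1/(n-1)},
\]
where we split the inner integral at $|x-y|=m_k^{1/(n-1)}$. Since
$4^km_k^{1/(n-1)}\leq(2^n\eta)^{1/(n-1)}$, we have $m_{k+1}\leq4^{-n}m_k$
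for small $\eta$. This closes the induction, and $\mu_-(B_{1/2})=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:flat}}]
\step{Step 1: A cone of monotone directions.}
Let $v=v_{z,r/(3T)}$, with $T=T(n)$ to be chosen. By~\eqref{eq:L2}, $v$ is
as close as we wish to $\one_{\{y_n>0\}}$ in $L^2(B_{3T})$ if
$\varepsilon_0$ and $r_0$ are small. Let $e=(e',1)$ with $|e'|\leq1$.
Testing $\partial_ev$ with a fixed bump function gives
$(\partial_ev)_+(B_1)\geq c_0$, where $c_0$ does not depend on $T$. Also,
\[
 (\partial_ev)_-\leq\Psi_0(Dv),\qquad\Psi_0(p)=(|p'|-p_n)_+.
\]
Since $\Psi_0(e_n)=0$ and $I(v;B_{3T})\leq C_T$, Lemma~\ref{lem:closure}
shows that $\Psi_0(Dv)(B_{2T})$ tends to zero with $\varepsilon_0$ and
$r_0$, uniformly in $u$. We apply Lemma~\ref{lem:positive} to $e/c_0$, with
$N=N(n)$ given by~\eqref{eq:morrey} for $T=1$. We first fix $T$ large and
then take $\varepsilon_0,r_0$ small. With $R=r/(24T)$, the conclusion is
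\begin{equation}\label{eq:cone}
 |D_{x'}u|\leq\partial_nu\quad\text{in }B_{4R}(z).
\end{equation}
Thus, in $B_{2R}(z)$, the set $E$ lies above the graph of a $1$-Lipschitz
function $g$.

\step{Step 2: Improvement of the cone.}
Fix $y\in\Gamma\cap B_{2R}(z)$ and $i<n$. Let $\alpha\leq1/4$ and $J\geq1$
be chosen below. Put $R_k=2^{1-k}R$ and $\theta_k=2^{1+\alpha(J-k)}$. We
construct nested intervals $[a_k,b_k]$ of length $\theta_k$ such that
\begin{equation}\label{eq:intervals}
 a_k\partial_nu\leq\partial_iu\leq b_k\partial_nu\quad\text{in }B_{R_k}(y).
\end{equation}
For $k\leq J$, the intervals centered at $0$ will do, by~\eqref{eq:cone}.
Suppose that the intervals are constructed up to some $k\geq J$, and let
$v=v_{y,R_k}$. By symmetry we may assume that
$\partial_iv(B_1)\geq\frac12(a_k+b_k)\partial_nv(B_1)$. Set
\[
 a_{k+1}=a_k+\theta_k-\theta_{k+1},\qquad b_{k+1}=b_k,\qquad
 e=\frac{e_i-a_{k+1}e_n}{c_1\theta_k}.
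\]
Since $\theta_k-\theta_{k+1}\leq\theta_k/4$, estimates~\eqref{eq:morrey}
and~\eqref{eq:cone} give $\partial_ev(B_1)\geq1$ for a suitable $c_1(n)$.
The intervals are nested, so $a_{k+1}-a_{k-j}\leq\theta_{k-j}-\theta_{k+1}$.
Hence
\[
 (\partial_ev)_-\leq c_1^{-1}(2^{\alpha j}-2^{-\alpha})|Dv|
 \quad\text{in }B_{2^j},\qquad0\leq j\leq k.
\]
Take $T=2^{k-1}$. By~\eqref{eq:morrey}, the growth hypothesis of
Lemma~\ref{lem:positive} holds with $N=N(n)$, and
$|Dv|(B_{2^j})\leq C2^{j(n-1/2)}$. Therefore
\[
 \int_{B_{2T}}\frac{d(\partial_ev)_-}{(1+|x|)^n}+\frac{|e|}{\sqrt T}
 \leq C\sum_{j\geq0}(2^{\alpha j}-2^{-\alpha})2^{-j/2}+C2^{-J/4}.
\]
This is at most $\eta$ if $\alpha$ is small and $J$ is large, in terms of
$n$. The lemma gives~\eqref{eq:intervals} for $k+1$.

By~\eqref{eq:intervals}, $-\partial_ig\in[a_k,b_k]$ a.e.\ in
$\{|x'-y'|<R_k/2\}$, for $y\in\Gamma\cap B_R(z)$ and $k\geq1$. The
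oscillation of $\nabla g$ on balls of radius $t$ is thus at most
$C(t/r)^\alpha$, as claimed.
\end{proof}

\section{Blow-ups and the singular set}\label{sec:singular}

We first show that blow-ups are cones. We then classify the cones that
depend on at most three variables and estimate the dimension of $\Sigma$.

\subsection{A monotonicity formula}

Identify $\R^n$ with $\{y=0\}$ in $\R^{n+2}=\{X=(x,y):y\in\R^2\}$, and
extend $K$ by the same formula. Since
$n|\mathbb S^{n+1}|=2\pi|\mathbb S^{n-1}|$, we have $-\Delta K=2\pi\delta_0$
in $\R^{n+2}$. The \emph{extension} of a function $a$ is
$A(X)=\int_{\R^n}K(X-x)a(x)\,dx$; see~\cite{CHW}. With $\cZ=X\cdot\nabla$,
it satisfies
\begin{equation}\label{eq:ext}
 -\Delta A=2\pi\,a\otimes\delta_0,\qquad
 -\Delta\cZ A=2\pi\,(x\cdot Da)\otimes\delta_0.
\end{equation}
If $a$ is supported in $B_4$, then
\begin{equation}\label{eq:extbound}
 \int_{|X|<2}\bigl(A^2+(\cZ A)^2\bigr)\,dX\leq C\|a\|_2^2.
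\end{equation}
Indeed, $\|K(\cdot,y)\|_{L^1(B_6)}\leq C(1+|\ln|y||)$ and
$\|y\cdot\nabla_yK(\cdot,y)\|_{L^1}=1$. Moreover, Plancherel's theorem
gives $\|\nabla_xA\|_2=C\|a\|_2$, because
$\int_{\R^2}|\xi|^2(|\xi|^2+|\theta|^2)^{-2}d\theta=\pi$.

Let $\phi(X)=c\exp(-1/(1-|X|^2))$ for $|X|<1$ and $\phi=0$ otherwise,
normalized by $\int_{\R^n}\phi\,dx=1$. Write $\nabla\phi=-\omega X$, so
that $\omega$ is smooth and is positive in the unit ball. Put
$\langle h\rangle=(2\pi)^{-1}\int h\,\omega\,dX$. Then
$\langle1\rangle=1$, and $\langle\cZ A\rangle=-\int_{\R^n}\phi a$
by~\eqref{eq:ext}.

Let $U=U_{z,r}$ be the extension of $v=v_{z,r}$ minus the constant
$\ell=\ell(r)$. Define
\[
 \mathcal M(z,r)=\ell\int_{\R^n}\phi\,(\one_{\{v>0\}}-v)
 +\langle U+U\cZ U\rangle,\qquad
 \cD(z,r)=\bigl\langle(\cZ U+\tfrac12)^2\bigr\rangle.
\]

\begin{proposition}\label{prop:weiss}
For $z\in\Gamma\cap\Omega_\varrho$ and $r\leq r_0$, we have
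$|\mathcal M|\leq C$ and
\begin{equation}\label{eq:weiss}
 r\partial_r\mathcal M=2\cD-\frac1\ell\bigl\langle U(\cZ U+\tfrac12)
 \bigr\rangle-\int_{\R^n}\phi\,(v-\one_{\{v>0\}})^2
 \geq\cD-\frac C{\ell^2}.
\end{equation}
In particular, $\int_0^{r_0}\cD(z,r)\,dr/r\leq C$.
\end{proposition}

\begin{proof}
\step{Step 1: Bounds.}
By Proposition~\ref{prop:field}, the extension of $v\one_{B_4^c}$ is
$\ell+O(1)$ in the unit ball and has bounded gradient there.
With~\eqref{eq:extbound}, this gives
$\langle U^2+(\cZ U)^2\rangle\leq C$. By~\eqref{eq:L2}, $\mathcal M$ is
bounded and the inequality in~\eqref{eq:weiss} holds. The last assertion
follows from~\eqref{eq:weiss} by integration. It remains to prove the
identity.

\step{Step 2: A Pohozaev identity.}
For distinct $x,x'\in\R^n$, let $P=K(\cdot-x)$ and $P'=K(\cdot-x')$.
Convolving $\Delta(\phi P)$ with $K$ and evaluating at $x'$, we find
\[
 2\pi\bigl(\phi(x')-\phi(x)\bigr)K(x-x')
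 =\int P'\bigl(2\omega\cZ P+\dive(\omega X)P\bigr)\,dX.
\]
The integral of the absolute value is at most $C|x-x'|^{1-n}$ if
$x,x'\in B_2$, and at most $C(1+|x|)^{-n}(1+|x'|)^{-n}$ otherwise.

Let $a=f_\varepsilon$ be the approximation from the proof of
Proposition~\ref{prop:stab}, with center $z$ and radius $r$. Let $A$ be
its extension and $b=a(t\,\cdot)$, with $t$ close to $1$. We integrate the
preceding identity against $a(x)b(x')/(2\pi)$. By~\eqref{eq:form}, the
left side becomes $\cB(b,\phi a)-\cB(a,\phi b)$.
Using~\eqref{eq:scaling} and~\eqref{eq:semilinear}, we get
\[
 \int_{\R^n}\phi\bigl(b\,p(a)-a\,p(b)+ab\ln t\bigr)
 =\frac1{2\pi}\int A(tX)\bigl(2\omega\cZ A+\dive(\omega X)A\bigr)\,dX.
\]
Since $a\in H^1(B_3)$ and~\eqref{eq:extbound} holds, we may differentiate
at $t=1$:
\begin{equation}\label{eq:poho}
 \int_{\R^n}\bigl(\phi a^2-\dive(\phi x)\,q(a)\bigr)
 =2\langle(\cZ A)^2\rangle+\frac1{2\pi}\int\dive(\omega X)A\,\cZ A\,dX,
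\end{equation}
where
\[
 q(s)=2\int_0^sp-sp(s)
 =M^{-2}\Bigl(\Theta_\varepsilon(s)
 -\tfrac32\Theta_\varepsilon(s)\bigl(1-\Theta_\varepsilon(s)\bigr)\Bigr).
\]
Let $\varepsilon\to0$, using~\eqref{eq:approx} and~\eqref{eq:extbound},
and multiply by $M^2$. Then~\eqref{eq:poho} holds with $a$, $q(a)$ and $A$
replaced by $u_r=u(z+r\,\cdot)$, $\one_{\{u_r>0\}}$ and the extension $F_r$
of $u_r$. Since $F_r(X)=F_1(rX)$, this says that
\[
 \mathcal W:=\int_{\R^n}\phi\one_{\{u_r>0\}}+\langle F_r\cZ F_r\rangle
 \quad\text{satisfies}\quad
 r\partial_r\mathcal W=2\langle(\cZ F_r)^2\rangle-\int_{\R^n}\phi u_r^2.
\]

\step{Step 3: Renormalization.}
Put $\theta_k=\int_{\{v>0\}}\phi v^k$ for $k=0,1,2$. We have
$\sqrt\ell F_r=\ell+U$ and $\langle\cZ U\rangle=-\theta_1$. Hence
\[
 \mathcal W=\theta_0-\theta_1+\frac{\langle U\cZ U\rangle}\ell,\qquad
 \ell\,r\partial_r\mathcal W=2\langle(\cZ U)^2\rangle-\theta_2,\qquad
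 r\partial_r\langle U\rangle=\frac12-\theta_1-\frac{\langle U\rangle}{2\ell}.
\]
Since $\mathcal M=\ell\mathcal W+\langle U\rangle$ and
$r\partial_r\ell=-1$, it follows that
\[
 r\partial_r\mathcal M=2\langle(\cZ U)^2\rangle+\frac12-\theta_0-\theta_2
 -\frac1\ell\bigl\langle U(\cZ U+\tfrac12)\bigr\rangle.
\]
This is~\eqref{eq:weiss}, because
$2\cD=2\langle(\cZ U)^2\rangle-2\theta_1+\frac12$.
\end{proof}

\begin{lemma}\label{lem:conical}
In Corollary~\ref{cor:limits}, suppose that
$\int_0^{Tr_j}\cD(z_j,t)\,dt/t\to0$ for every $T$. Then $\cC$ is a cone
with vertex $0$, and $|\cC\cap B_1|=|B_1|/2$.
\end{lemma}

\begin{proof}
Given $T$, choose $t_j\in[T,2T]$ with $\cD(z_j,t_jr_j)\to0$, and assume
that $t_j\to t$. Then $v_{z_j,t_jr_j}\to\one_{\cC/t}$, and
$\cZ U_{z_j,t_jr_j}\to-1/2$ in $L^2(\omega\,dX)$. By~\eqref{eq:ext},
$x\cdot D\one_{\cC/t}=0$ in $B_1$ and $\int_{\cC/t}\phi=1/2$. The claim
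follows, since $T$ is arbitrary and $\phi$ is radial.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:singular}, parts (i) and
(ii)}]
Part~(i) follows from Corollary~\ref{cor:limits},
Proposition~\ref{prop:weiss} and Lemma~\ref{lem:conical}.

For part~(ii) we may assume that $P_1(F;B_T)<\infty$. Fix $R>4T$ and put
$v=v_{z,r_j}$, $\varphi=(\one_F-v)\one_{B_T}$ and $\tau=\cT_Rv-\ell$.
Minimality and~\eqref{eq:form} with $t=R$ give
\begin{align*}
 \ell\int_{B_T}(v-\one_{\{v>0\}})^2
 &\leq\frac12\iint_{|x-y|<R}\bigl(|\delta(v+\varphi)|^2-|\delta v|^2\bigr)K\\
 &\quad-\ln R\int_{B_T}(\one_F-v^2)-2\int\tau\varphi.
\end{align*}
By the volume constraint, $\int_{B_T}(\one_F-v^2)$ and $\int\varphi$ tend
to zero as $j\to\infty$. By Proposition~\ref{prop:field}, for large $j$ we
have $|\tau(0)|\leq C_R$ and $|\tau-\tau(0)|\leq C_TR^{-1/2}$ in $B_T$.
In the double integral we use Fatou's lemma on $B_T\times B_T$ and
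dominated convergence on the remaining pairs. This yields
$P_R(F;B_T)-P_R(\cC;B_T)\geq-C_TR^{-1/2}$.
\end{proof}

\subsection{Cones in dimensions two and three}

Steps~2--4 of the next proof follow the scheme of~\cite{Th,Ts}.

\begin{lemma}\label{lem:cones}
Let $\cC$ be as in Lemma~\ref{lem:conical}. Suppose that $n=2$, or that
$n\geq3$ and $\cC=\cC'\times\R^{n-3}$. Then $\cC$ is a half-space.
\end{lemma}

\begin{proof}
It suffices to show that the inner normal $\nu$ is constant.

\step{Step 1: The plane.}
For $n=2$, the integral of $K\,d(\partial_e\one_\cC)_+d(\partial_e\one_\cC)_-$
over $B_\rho\times B_\rho$ is finite and, by scaling, independent of
$\rho$. Letting $\rho\to0$ shows that it vanishes. Thus $\nu\cdot e$ has
one sign for each $e$, and $\nu$ is constant.

\step{Step 2: Reduction to the link.}
Let $n\geq3$, $|a|\leq1$ and $\psi=1-a\cdot\nu$. Apply~\eqref{eq:stab} for
the family~\eqref{eq:typeB} to $\chi(x')\beta(x''/T)$, where $x'\in\R^3$,
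$x''\in\R^{n-3}$ and $\|\beta\|_2=1$. By the perimeter bound in
Corollary~\ref{cor:limits}, the squared increments of $\beta$ contribute
$O(T^{n-4})$. Dividing by $T^{n-3}$ and letting $T\to\infty$, we obtain the
same inequality for $\cC'$ and $\chi$, with kernel $|x-y|^{-3}$.

Let $\mathcal A=\cC'\cap\mathbb S^2$, and let $S$ be its reduced boundary,
of length $|S|$. Since $\mathcal A$ has area $2\pi$, the spherical
isoperimetric inequality gives $|S|\geq2\pi$. For $s\in[-1,1)$, set
\[
 N_\tau(s)=(2\cosh\tau-2s)^{-3/2},\quad
 k=\int_\R\cosh(\tau/2)N_\tau\,d\tau,\quad
 h=\int_\R\bigl(\cosh(\tau/2)-1\bigr)N_\tau\,d\tau.
\]
Below these kernels are evaluated at $s=\xi\cdot\xi'$, and primes denote
values at $\xi'\in S$. Now take
$\chi(x)=|x|^{-1/2}\beta(T^{-1}\ln|x|)$, with $\beta\in C_c^\infty(\R)$ and
$\|\beta\|_2=1$, and write $x=e^t\xi$, $y=e^{t+\tau}\xi'$. After integration
in $t$, the kernel on the left of the stability inequality is
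$Te^{\tau/2}N_\tau$. The kernel on the right is
\[
 T\Bigl(\cosh\frac\tau2-\int\beta\,\beta(\cdot+\tau/T)\Bigr)N_\tau
 \leq T\Bigl(1+\frac C{T^2}\Bigr)\Bigl(\cosh\frac\tau2-1\Bigr)N_\tau.
\]
Letting $T\to\infty$, we find
\begin{equation}\label{eq:link}
 \int_S\psi\,m\leq\iint_{S\times S}\psi\psi'h,\qquad
 m(\xi):=\int_S(1-\nu\cdot\nu')k\,d\xi'.
\end{equation}
The right side is finite, because $h\leq C\ln(4/|\xi-\xi'|)$ and $S$ has
length at most $Ct$ in balls of radius $t$.

\step{Step 3: Kernel estimates.}
Substituting $2\sinh(\tau/2)=\sqrt{2-2s}\,\tan\vartheta$ gives
$k=1/(1-s)\geq1/2$ and
\begin{equation}\label{eq:ratio}
 \frac hk=\int_0^{\pi/2}\Bigl(1-\bigl(1+\tfrac{1-s}2\tan^2\vartheta
 \bigr)^{-1/2}\Bigr)\cos\vartheta\,d\vartheta\leq1-\frac\pi4.
\end{equation}
Let $e\perp\xi$ be a unit vector and $\tau\neq0$. The divergence theorem on
the sphere gives
\[
 \int_SN_\tau\,e\cdot\nu'\,d\xi'
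 =\int_{\mathcal A}(e\cdot\xi')\bigl(s\,\partial_sN_\tau+2N_\tau\bigr)d\xi'.
\]
Since $s\,\partial_sN_\tau\geq-\frac34N_\tau$, the right side is largest
when $\mathcal A$ is the hemisphere $\{e\cdot\xi'>0\}$. Hence
\begin{equation}\label{eq:hemisphere}
 \int_Sh\,\nu\cdot\nu'\,d\xi'\leq
 h_*:=\int_0^{2\pi}h(\cos\vartheta)\,d\vartheta.
\end{equation}
For $\tau>0$, the means of $(2\cosh\tau-2\cos\vartheta)^{-j}$ over
$\vartheta$ are $1/(2\sinh\tau)$ for $j=1$ and $\cosh\tau/(4\sinh^3\tau)$
for $j=2$. By the Cauchy--Schwarz inequality and
$\cosh\tau<2\cosh^2(\tau/2)$, the mean of $N_\tau$ is less than
$\cosh(\tau/2)/(2\sinh^2\tau)$. Therefore
\begin{equation}\label{eq:hardy}
 h_*<\pi\int_0^\infty\frac{dt}{\cosh t\,(1+\cosh t)}
 =\pi\Bigl(\frac\pi2-1\Bigr).
\end{equation}

\step{Step 4: Conclusion.}
By~\eqref{eq:ratio} and~\eqref{eq:hemisphere},
$\int_Sh\,d\xi'\leq(1-\pi/4)m+h_*$. We insert this in~\eqref{eq:link}, using
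$2\psi\psi'\leq\psi^2+\psi'^2$ and $0\leq\psi\leq2$, and obtain
\[
 \Bigl(\frac\pi2-1\Bigr)\int_S\psi\,m\leq h_*\int_S\psi^2.
\]
Choose $a=|S|^{-1}\int_S\nu$. Then $m\geq\frac12|S|\psi\geq\pi\psi$.
By~\eqref{eq:hardy}, $\psi=0$ a.e. This means that $\nu=a$ a.e.
\end{proof}

\subsection{Dimension reduction}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:singular}, part (iii)}]
Fix $\gamma\in(0,1/4)$. We claim that there is $\eta\in(0,r_0)$ such that,
for every ball $B_r(x)$ with $r\leq\eta^2$, the set
\[
 \Bigl\{z\in\Sigma\cap\Omega_\varrho\cap B_r(x):
 \int_0^{r/\eta}\cD(z,t)\,\frac{dt}t\leq\eta\Bigr\}
\]
is empty if $n\leq3$, and lies within distance $\gamma r$ of an affine
$(n-4)$-plane if $n\geq4$.

Suppose that this fails for $\eta_j\to0$ and balls of radii
$r_j\leq\eta_j^2$. Put $k=\max\{n-3,0\}$. In the corresponding sets we can
choose points $z_j^0,\dots,z_j^k$, each at distance at least $\gamma r_j$
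from the affine span of the preceding ones. Along a subsequence,
$v_{z_j^0,r_j}\to\one_\cC$ and $(z_j^i-z_j^0)/r_j\to p^i$, where
$p^1,\dots,p^k$ are linearly independent. By Lemma~\ref{lem:conical},
$(x-p^i)\cdot D\one_\cC=0$ for $0\leq i\leq k$, with $p^0=0$. Thus $\cC$
is invariant under translations along $p^1,\dots,p^k$, and
Lemma~\ref{lem:cones} shows that it is a half-space. By
Theorem~\ref{thm:flat}, $z_j^0\notin\Sigma$ for large $j$. This
contradiction proves the claim.

By Proposition~\ref{prop:weiss}, $\Sigma\cap\Omega_\varrho$ is the union of
the sets
\[
 \Sigma_i=\Bigl\{z\in\Sigma\cap\Omega_\varrho:
 \int_0^{\eta/i}\cD(z,t)\,\frac{dt}t\leq\eta\Bigr\},\qquad i\geq1.
\]
They are empty if $n\leq3$. If $n\geq4$ and $r\leq\eta^2/i$, the claim shows
that $\Sigma_i\cap B_r(x)$ is covered by $C\gamma^{4-n}$ balls of radius
$2\gamma r$. Iterating this covering, we see that each $\Sigma_i$, and
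hence $\Sigma\cap\Omega_\varrho$, has Hausdorff dimension at most
\[
 \frac{\ln(C\gamma^{4-n})}{\ln(1/(2\gamma))}.
\]
We let $\gamma\to0$ and then $\varrho\to0$.
\end{proof}

\end{document}
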